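\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{fullpage, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\title{Online Matrix-Vector Multiplication and Dynamic Reachability\\ in $n^{3-\Omega(1/\lg\lg n)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that an $n\times n$ matrix of $O(\lg n)$-bit integers can be preprocessed deterministically in $n^{2+\delta}$ time, for any fixed $\delta>0$, so that each matrix-vector product takes $n^{2-\Omega(1/\lg\lg n)}$ time. This solves Online Matrix-Vector multiplication (OMv), and reachability in directed graphs under edge insertions, in total time $n^{3-\Omega(1/\lg\lg n)}$. The best previous bound for OMv was $n^3/2^{\Omega(\sqrt{\lg n})}$. The same construction gives protocols with very little communication for the multiphase game, which was proposed as a route to polynomial lower bounds for dynamic graph problems. It also shows that non-linear data structures can beat linear ones by a polynomial factor on linear problems.
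\end{abstract}

\section{Introduction}
Reachability in directed graphs is the standard test case for the complexity of dynamic graph problems. For an $n$-node graph under edge insertions, data structures from the 1980s answer queries in constant time and spend $O(n^3)$ time on all insertions together~\cite{IK83,Ita86}. In a dense graph, this is linear time per insertion. The unconditional lower bounds, which concern worst case update time, are exponentially smaller. Larsen and Yu~\cite{LY23} proved the first super-logarithmic one, $\tilde\Omega(\lg^{3/2}n)$ per operation, and Ko~\cite{Ko26} recently raised it to $\Omega((\lg n/\lg\lg n)^2)$. There is evidence that the known techniques go no further~\cite{KLMS26}.

The problem is nevertheless believed to be polynomially hard. One reason used to be the 3SUM conjecture, which has now been refuted~\cite{AV26}. The main remaining reason is the Online Matrix-Vector (OMv) conjecture~\cite{HKNS15}. It says that $n^{3-o(1)}$ time is needed to multiply an $n\times n$ Boolean matrix by $n$ vectors that arrive one at a time. The main proposal for an unconditional proof is \Pat's multiphase communication game~\cite{Pat10}. Both express the same intuition, namely that the inner products of one vector with many unrelated rows can share very little work. We show that they can share much more work than was known. Our main result is the following

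\begin{theorem}
\label{thm:mv}
Fix constants $c,\delta>0$. Any $n\times n$ integer matrix $M$ with entries of absolute value at most $n^c$ can be preprocessed in $O(n^{2+\delta})$ time such that, for any integer vector $v$ with entries of absolute value at most $n^c$, the product $Mv$ can be computed in worst case time
\[
n^{2-\Omega(1/\lg\lg n)}.
\]
The data structure is deterministic and runs on a word-RAM with $O(\lg n)$-bit words.
\end{theorem}

In particular, OMv can be solved in $n^{3-\Omega(1/\lg\lg n)}$ time. The fastest previous algorithm is due to Larsen and Williams~\cite{LW17} and takes $n^3/2^{\Omega(\sqrt{\lg n})}$ time. It is randomized, amortized and specific to the Boolean semiring. For products over $\F_2$ or over the integers, we know of no earlier saving beyond polylogarithmic factors~\cite{Wil07}. The new saving carries over to the graph problem.

\begin{theorem}
\label{thm:reach}
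There is a deterministic data structure for Dynamic Reachability in $n$-node directed graphs under edge insertions, with constant query time and total update time $n^{3-\Omega(1/\lg\lg n)}$.
\end{theorem}

Such a data structure solves OMv within the same time bound~\cite{HKNS15}, so no earlier one can have saved more than the Larsen--Williams algorithm does. When computation is free, our savings become polynomial or larger. The multiphase game, which we recall in Section~\ref{sec:prev}, is played with $m$ subsets of $[n]$. In the formulation of Ko and Weinstein~\cite[Conjecture~1.1]{KW20}, the conjecture about it is that $o(m)$ bits of advice leave a need for $n^{\eps}$ bits of communication. The best previous protocol communicates $O(\sqrt n\lg m)$ bits~\cite{CEEP16}, and $\sqrt n$ is essentially optimal for several restricted kinds of protocols~\cite{CEEP16,KW20}.

\begin{theorem}
\label{thm:game}
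There is a constant $C$ such that the following holds for every fixed $0<\eps\le 1/2$ and all large $n$. If $m\ge n^{C\lg(1/\eps)}$, then the multiphase game has a deterministic protocol with $O(m\lg^2 n/n)$ bits of advice and $n^{\eps}$ bits of communication. If $m\ge n^{C\lg\lg n}$, then $O(\lg n\lg\lg n)$ bits of communication suffice with the same amount of advice.
\end{theorem}

Thus no single exponent $\eps$ makes the conjecture true for all polynomial $m$. Our last result answers a long-standing question about linear problems: can non-linear data structures, or non-linear gates, help substantially in computing a linear map~\cite{JS11,Dru12,DGW19}?

\begin{theorem}
\label{thm:linear}
For every $\gamma>0$, there is a $\delta>0$ such that the following holds for all large $n$, all $m\ge n^{1+\gamma}$ and all $M\in\F_2^{m\times n}$. A vector $v\in\F_2^n$ can be stored in $m/n^{\delta}$ bits such that any coordinate of $Mv$ is determined by $n^{1-\delta}$ non-adaptive bit probes. Furthermore, every linear map $\F_2^n\to\F_2^n$ has a depth-$2$ circuit with arbitrary gates and $n^{2-\Omega(1)}$ wires.
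\end{theorem}

For most matrices with $m=n^{O(1)}$ rows, a linear data structure of the same size needs $\Omega(n/\lg n)$ probes (see Section~\ref{sec:linear}). For most square matrices, a linear circuit needs $\Omega(n^2/\lg n)$ wires~\cite{Lup56}.

These results have limits. The saving in Theorem~\ref{thm:mv} is a factor $\lg\lg n$ in the exponent short of refuting the OMv conjecture. Theorem~\ref{thm:game} leaves room for a polynomial lower bound when $m$ is one fixed polynomial, or when the advice is nearly linear in $n$, and such a bound would suffice for \Pat's program. We prove no new lower bound, and our constants are far too large for practical use.

All four theorems come from one short algebraic construction. We first review the models and the earlier techniques, and then explain what the construction does differently.

\subsection{Matrix-Vector Products with Preprocessing}
\label{sec:prev}
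Theorems~\ref{thm:mv} and~\ref{thm:reach} count all operations of a word-RAM. The data structure in Theorem~\ref{thm:linear} is in the cell probe model~\cite{Yao81} with one-bit cells. There, the matrix is part of the problem definition, and only accesses to the stored bits are charged. Our running example is the product of a matrix with a vector $v$ of zeros and ones.

\paragraph{Table Lookups.}
The Four Russians method~\cite{ADKF70} cuts $v$ into blocks of $D$ coordinates. For every row and every block, it tabulates the inner product for all $2^D$ values of the block. One lookup then replaces $D$ multiplications, and polynomial space permits $D=O(\lg n)$. Williams~\cite{Wil07} saved a second logarithmic factor over finite semirings. In both methods, the key used in a lookup is the block itself. Far better data structures exist for special matrices, such as that of Kedlaya and Umans~\cite{KU11} for polynomial evaluation, but they rely on the structure of the matrix.

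\paragraph{The Boolean Semiring.}
If a Boolean product $u^{\top}Mv$ is zero, then an entire submatrix of $M$ is zero. Larsen and Williams~\cite{LW17} remember such submatrices and use the polynomial method to list the entries that these do not cover. In the cell probe model, the listing is free and the saving is polynomial~\cite{LW17,CKL18}. On a RAM, the listing limits the saving to $2^{\Theta(\sqrt{\lg n})}$. Over a field, a zero product says nothing about individual entries, so the approach does not apply.

\paragraph{The Multiphase Game.}
Alice holds sets $S_1,\dots,S_m\subseteq[n]$, Bob holds a set $T\subseteq[n]$, and both know an index $i\in[m]$. Charlie sees all the sets but not $i$, and sends Bob a private message, the \emph{advice}. Alice and Bob then communicate to decide whether $S_i\cap T=\emptyset$. A fast data structure for Dynamic Reachability gives a protocol in which the advice consists of the cells written while $T$ is inserted~\cite{Pat10}. Advice of $o(m)$ bits carries almost no information about a typical $S_i$, which suggests that it is useless. Chattopadhyay, Edmonds, Ellen and Pitassi~\cite{CEEP16} showed that it can reduce the communication to roughly the complexity of set disjointness under product distributions, which is about $\sqrt n$. Ko and Weinstein~\cite{KW20} proved an $\Omega(\sqrt n)$ lower bound when Alice speaks first and only her first message may depend on the sets other than $S_i$. In our protocol, Bob speaks first and Alice's reply depends on many of her sets.

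\subsection{Technical Barriers Overcome}
\label{sec:new}
We also use table lookups, but a key of $O(\lg n)$ bits will stand for a block of $D=2^{\Omega(\lg n/\lg\lg n)}$ coordinates. The first obstacle is that so short a key, chosen without knowledge of the row, cannot determine the inner product. We therefore use different keys in different rows and allow every single lookup to be wrong. We only ask that the \emph{vector} of errors, taken over a large group of rows, lies in a fixed subspace of small dimension. A linear map that vanishes on this subspace then removes all the errors at once. Forcing unwanted terms into a common subspace is reminiscent of interference alignment~\cite{CJ08}.

To control the errors, we index the rows by the points of a vector space of dimension $\Theta(k)$, where $k=\Theta(\lg D)$. Each column of the matrix is then a polynomial. So is each entry of the key, which has the form $b_i=\sum_j v_jf_{j,i}$ for fixed polynomials $f_{j,i}$. The second obstacle is that all $D$ coordinates of $v$ are mixed in each $b_i$. We separate them by giving every column $j$ its own notion of degree, namely the degree along a $k$-dimensional subspace assigned to $j$. With an error-correcting code, we arrange that $f_{j,i}$ has degree $14k$ in this sense, while every $f_{j',i}$ with $j'\ne j$ has degree at most $12k$. Seen from column $j$, the entry $b_i$ is thus $v_jf_{j,i}$ plus an error of lower degree.

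This drop in degree is far too small, which is the third obstacle. We amplify it by writing column $j$ in terms of long products $f_1\cdots f_P$ of the polynomials $f_{j,i}$. Expand $\prod_i\bigl(b_i+(f_i-b_i)\bigr)$ and keep the terms in which most factors are $b_i$'s. The result can be computed from the key, and it equals $v_jf_1\cdots f_P$ up to terms in which at least half of the factors are errors. Splitting a product by majority is an old idea from simultaneous message protocols and private information retrieval~\cite{BGKL03,BIK05}, and it also underlies the Croot--Lev--Pach lemma~\cite{CLP17}. In our setting, it lowers the total degree by a constant fraction. The degree of a random monomial is sharply concentrated, so the error lands in a subspace with a $2^{-\Omega(k)}$ fraction of the full dimension. We can afford one such subspace for each of $2^{\Omega(k)}$ columns.

The products have $\Omega(k)$ factors of degree $\Theta(k)$ in $\Theta(k)$ variables, so we need a field with $\Omega(k)$ elements. A group then has $k^{\Theta(k)}$ rows, and it must fit in the matrix. This is the source of the factor $\lg\lg n$.

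\section{Key Schemes}
\label{sec:keys}
We now define the object that all our results use. Let $\F$ be a finite field and let $\cP$ be a finite set, whose elements we call points. A \emph{key scheme} of width $D$ and key length $t$ consists of a linear map $\kappa_p:\F^D\to\F^t$ for each $p\in\cP$ and a subspace $\cA\subseteq\F^{\cP}$, called the \emph{error space}. We require that for every matrix $S\in\F^{\cP\times D}$, there are \emph{tables} $Z_p:\F^t\to\F$ such that
\begin{equation}
\label{eq:scheme}
\err(S,v):=\Bigl(Z_p\bigl(\kappa_p(v)\bigr)\Bigr)_{p\in\cP}-Sv\ \in\ \cA
\qquad\text{for all } v\in\{0,1\}^D.
\end{equation}
We call $\kappa_p(v)$ the \emph{key} of $v$ at $p$. The keys and the error space do not depend on $S$, and the tables do not depend on $v$.

It is essential that the tables may be non-linear. If they were linear, every $S$ would be described by $t|\cP|+D\dim\cA$ field elements, which is impossible when $t\ll D$ and $\dim\cA\ll|\cP|$.

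\subsection{Existence}
The next theorem is the technical core of the paper. The case $s=1$ has the shortest keys and gives the algorithms. The case of constant $r$ has only $D^{O(1)}$ points and gives the polynomial savings.

\begin{theorem}
\label{thm:keys}
Let $r\ge100$ and $s\ge1$ be integers, let $k=rs$, and let $\F$ be a finite field with $q>700r$ elements. There is a key scheme over $\F$ with
\[
|\cP|=q^{17k},\qquad D=\bigl\lfloor 2^{k/10000}\bigr\rfloor,\qquad t=\binom{k}{s},\qquad \dim\cA\le\frac{2|\cP|}{D}.
\]
If $s=1$ and $q$ is prime, then the maps $\kappa_p$, a basis of $\cA$, and all tables for a given $S$ can be computed deterministically in $|\cP|^{O(1)}$ time.
\end{theorem}

The applications use only this statement, so we postpone the proof to Section~\ref{sec:defer}.

\section{Data Structure Problems}
We pass from key schemes to graphs through two intermediate problems. This section defines them along with the graph problem itself.

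\paragraph{Modular Matrix-Vector Multiplication.}
This is a static problem. The input is a prime $q$ and a matrix $M\in\F_q^{n\times n}$. A query is a vector $v\in\{0,1\}^n$, and the answer is $Mv\in\F_q^n$.

\paragraph{Set Difference.}
This is a dynamic problem on $n$ initially empty sets $R_1,\dots,R_n\subseteq[n]$. An update adds a new element to one of the sets, so there are at most $n^2$ updates. A query $(a,b)$ must return an element of $R_a\setminus R_b$ or report that there is none.

\paragraph{Dynamic Reachability.}
We start from $n$ nodes and no edges. An update inserts a new directed edge, so again there are at most $n^2$ updates. Cycles are allowed. A query $(x,y)$ asks whether there is a directed path from $x$ to $y$.

\section{Dynamic Reachability to Matrix-Vector Multiplication}
Matrix-vector multiplication is usually reduced to Dynamic Reachability in order to argue hardness. Here we need the opposite direction.

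\begin{theorem}
\label{thm:reduction}
Let $1\le g\le n^{1/8}$ be an integer. Suppose that any matrix in $\{0,1\}^{n\times n}$ can be preprocessed in $O(n^{5/2})$ time such that its integer product with any vector in $\{0,1\}^n$ takes $O(n^2/g^3)$ time. Then Dynamic Reachability can be solved with constant query time and total update time $O(n^3/g)$. The reduction is deterministic.
\end{theorem}

Theorem~\ref{thm:mv} with $\delta=1/2$ satisfies the hypothesis with $g=n^{\Omega(1/\lg\lg n)}$, and Theorem~\ref{thm:reach} follows. We prove Theorem~\ref{thm:reduction} by way of Set Difference.

\paragraph{Reduction for Set Difference.}
We solve Set Difference with query time $O(n/g)$ and total update time $O(n^3/g)$. Partition $[n]$ into groups $U_1,\dots,U_g$ of size at most $\lceil n/g\rceil$. For each $a$, keep a \emph{snapshot} $R'_a\subseteq R_a$, and a list of the elements of $R_a\setminus R'_a$, called the \emph{buffer}. Both $R_a$ and $R'_a$ are stored as bit arrays. For all $a,b\in[n]$ and $i\in[g]$, we maintain the count
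\[
N(a,b,i)=|R'_a\cap R'_b\cap U_i|.
\]
We also keep a matrix-vector data structure for the matrix whose rows were the snapshots at the time of the last rebuild. A set is \emph{dirty} if its snapshot has changed since then. We rebuild whenever $\lceil n/g^2\rceil$ sets are dirty.

An update appends its element to a buffer. When the buffer of $R_a$ reaches size $\lceil n/g\rceil$, we \emph{flush} it: we set $R'_a=R_a$, mark $R_a$ as dirty, and recompute $N(a,b,i)=N(b,a,i)$ for all $b$ and $i$. The $g$ products with the indicator vectors of the sets $R'_a\cap U_i$ give these counts for all $R_b$ that are not dirty. For each dirty $R_b$, one scan in $O(n)$ time gives all $g$ counts. A flush thus takes $O(n^2/g^2)$ time. Each set is flushed at most $g$ times, so all flushes together take $O(n^3/g)$ time. There are $O(g^3)$ rebuilds, which take $O(g^3n^{5/2})=O(n^3/g)$ time. This also covers the initialization.

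To answer a query $(a,b)$, start from the numbers
\[
N(a,a,i)-N(a,b,i)=|(R'_a\setminus R'_b)\cap U_i|.
\]
The sets $R'_a\setminus R'_b$ and $R_a\setminus R_b$ can differ only in elements of the two buffers. Inspecting each such element once therefore gives $|(R_a\setminus R_b)\cap U_i|$ for all $i$. If one of these numbers is positive, we scan that group to find an element. The time is $O(g+n/g)=O(n/g)$.

\paragraph{Full Reduction.}
We store the transitive closure as a bit matrix, so a reachability query takes constant time. Let $\Out(x)$ be the set of nodes that $x$ reaches, and let $\In(x)$ be the set of nodes that reach $x$. Both start as $\{x\}$. We keep one Set Difference structure for each of the two families. \emph{Recording} a pair $(x,y)$ means setting its bit, adding $y$ to $\Out(x)$, and adding $x$ to $\In(y)$.

Suppose that the edge $(u,v)$ is inserted. If $u$ already reaches $v$, we do nothing. Otherwise, we must record the missing pairs of $\In(u)\times\Out(v)$. As long as there is an $x\in\In(u)\setminus\In(v)$, we \emph{process} $x$. This means that we repeatedly find a $y\in\Out(v)\setminus\Out(x)$ and record $(x,y)$, until no such $y$ remains.

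The sets $\In(u)$ and $\Out(v)$ do not change during these loops, because the pairs $(x,u)$ with $x\in\In(u)$ and the pairs $(v,y)$ with $y\in\Out(v)$ are already present. At the end, every $x\in\In(u)$ lies in $\In(v)$. Either it did so before the insertion, and then $\Out(v)\subseteq\Out(x)$ by transitivity, or it has been processed. Hence the closure is correct.

Processing $x$ records at least the pair $(x,v)$, and the node $u$ is always processed. The number of Set Difference queries is therefore proportional to the number of recorded pairs, which is at most $n^2$ over all insertions. These queries take $O(n^3/g)$ time in total. This proves Theorem~\ref{thm:reduction}.

\section{Upper Bound for Matrix-Vector Multiplication}
We now prove Theorem~\ref{thm:mv}. The main step is to turn a key scheme into a data structure for the modular problem.

\begin{lemma}
\label{lem:modular}
Let $k\ge20000$ be an integer and let $q>700k$ be a prime with $q^{17k}\le\sqrt n$. Then Modular Matrix-Vector Multiplication can be solved deterministically with preprocessing time $n^2q^{O(k)}$ and query time $O(n^2/2^{k/10000})$.
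\end{lemma}

We first derive Theorem~\ref{thm:mv} from the lemma. We may assume that $n$ is large. The entries of $Mv$ have absolute value at most $n^{2c+1}$, so they are determined by their residues modulo any $\lceil(2c+1)\lg n\rceil+2$ distinct primes. By the prime number theorem, we can choose all these primes in the interval $(700\lg n,\lg^2n]$. Let
\[
k=\lfloor\eta\lg n/\lg\lg n\rfloor
\]
for a constant $\eta>0$. Each chosen prime $q$ satisfies $q^k\le n^{2\eta}$. If $\eta$ is small enough in terms of $\delta$, then Lemma~\ref{lem:modular} applies to $M\bmod q$, with preprocessing time $O(n^{2+\delta/2})$ per prime.

Given $v$, we reduce it modulo each $q$ and split the residues into binary digits. This writes $v\bmod q$ as a linear combination of $O(\lg q)$ vectors in $\{0,1\}^n$. We multiply each of them by $M\bmod q$ and recover $Mv$ by Chinese remaindering. The total time is
\[
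\frac{n^2\lg^{O(1)}n}{2^{k/10000}}=n^{2-\Omega(1/\lg\lg n)},
\]
which proves Theorem~\ref{thm:mv}.

\begin{proof}[Proof of Lemma~\ref{lem:modular}]
Take the key scheme of Theorem~\ref{thm:keys} over $\F=\F_q$ with $s=1$ and $r=k$. It has $t=k$, $D\ge4$ and $|\cP|\le\sqrt n$. Let $h=|\cP|-\dim\cA$, so that $h\ge|\cP|/2$. By Gaussian elimination, compute a surjective linear map $A:\F^{\cP}\to\F^h$ with kernel $\cA$, and a linear map $E:\F^h\to\F^{\cP}$ such that $AE$ is the identity.

Pad $M$ with zeros and cut it into blocks $M_{I,J}$ of size $h\times D$. For every block, compute and store the tables $Z^{I,J}_p$ for the matrix $S=EM_{I,J}$. There are at most $n^2$ blocks, so this takes $n^2|\cP|^{O(1)}=n^2q^{O(k)}$ time.

Let $v$ be a query, cut into blocks $v_J\in\{0,1\}^D$. We answer it in three steps.
\begin{enumerate}
\item Compute the key $\kappa_p(v_J)$ for all $p$ and $J$, and encode it as an integer less than $q^k$. Such an integer fits in a word. This step takes $O(nk|\cP|)$ time.
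\item For every $I$ and $p$, compute $z_I(p)=\sum_JZ^{I,J}_p(\kappa_p(v_J))$. The number of lookups and additions is $\lceil n/h\rceil\cdot\lceil n/D\rceil\cdot|\cP|=O(n^2/D)$.
\item Output $Az_I$ as block $I$ of the answer. Over all $I$, this takes $O(n|\cP|)$ time.
\end{enumerate}
By~\eqref{eq:scheme}, the vector $z_I$ differs from $\sum_JEM_{I,J}v_J$ by an element of $\cA$. Hence $Az_I=\sum_JM_{I,J}v_J$, as required. Finally, $kD|\cP|\le|\cP|^2\le n$, so the first and third steps also take $O(n^2/D)$ time.
\end{proof}

\section{Upper Bounds with Free Computation}
When computation is free, the tables need not be stored, and we can afford longer keys. In this section we also treat the errors differently. Instead of projecting them away, we write them down, using $\dim\cA$ field elements for each error vector.

\subsection{The Multiphase Game}
In the protocol, Bob sends a key, Alice returns table entries, and Charlie supplies the errors. A little extra work is needed to pass from inner products over $\F$ to disjointness.

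\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $r$ be an integer with $100\le r\le\lceil10^4\lg n\rceil$, to be chosen later. Let $s=\lceil10^4\lg n/r\rceil$, and let $q$ be the least power of two above $700r$. Then $10^4\lg n\le k=O(\lg n)$, and the key scheme of Theorem~\ref{thm:keys} has
\[
D\ge n,\qquad n^2\le|\cP|\le n^{O(\lg r)},\qquad t\le(3r)^s\le3r\cdot n^{10^4\lg(3r)/r}.
\]
Assume that $m\ge|\cP|$. Let $v\in\{0,1\}^D$ be the indicator vector of $T$, padded with zeros.

Consider $\lceil2\lg n\rceil$ random matrices $M_a\in\F^{m\times D}$. The entries $(i,j)$ with $j\in S_i$ are independent and uniform, and all other entries are zero. If $S_i\cap T=\emptyset$, then $(M_av)_i=0$ for all $a$. Call $i$ \emph{misleading} for $T$ if $(M_av)_i=0$ for all $a$ even though $S_i\cap T\ne\emptyset$. For a fixed $T$, each index is misleading with probability at most $n^{-2}$, independently of the other indices. Let $z=\lceil m/n\rceil\ge n$. The probability that at least $z$ indices are misleading is at most
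\[
\binom mz n^{-2z}\le(3n)^zn^{-2z}<2^{-n}.
\]
Hence some choice of the matrices has fewer than $z$ misleading indices for every $T$. Alice and Charlie both know $S_1,\dots,S_m$, and they use the lexicographically first such choice. They pad each $M_a$ with zero rows, cut it into blocks $M_{a,I}\in\F^{\cP\times D}$, and fix tables for each block by a common rule.

Charlie sends Bob the set of misleading indices, which takes $O(z\lg n)$ bits. He also sends $\err(M_{a,I},v)$ for all $a$ and $I$, in a fixed basis of $\cA$. The latter takes at most
\[
\lceil2\lg n\rceil\cdot\lceil m/|\cP|\rceil\cdot\frac{2|\cP|}{D}\cdot\lg q=O(m\lg^2n/n)
\]
bits. Suppose that row $i$ is the point $p$ of block $I$. Bob sends $\kappa_p(v)$ to Alice. For every $a$, she returns the value on this key of the table $Z_p$ for $M_{a,I}$. Bob subtracts the errors and obtains all the values $(M_av)_i$. The sets are disjoint exactly when all these values are zero and $i$ is not misleading.

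The communication is $O((t+\lg n)\lg q)$ bits. For the first claim, choose $r=(1/\eps)^{O(1)}$ large enough that $10^4\lg(3r)/r\le\eps/2$. The communication is then at most $n^\eps$ for large $n$, and $|\cP|=n^{O(\lg(1/\eps))}$. For the second claim, choose $r=\lceil10^4\lg n\rceil$. Then $s=1$, $t=r$, $\lg q=O(\lg\lg n)$ and $|\cP|=n^{O(\lg\lg n)}$.
\end{proof}

\subsection{Non-Linear Data Structures for Linear Problems}
\label{sec:linear}
We first recall the bound for linear data structures. Such a structure stores $\sigma$ linear forms of $v$ and answers each query with the sum of at most $\tau$ of them. At most $2^{\sigma n}(\sigma+1)^{\tau m}$ of the $2^{mn}$ matrices can be handled in this way. For $\sigma\le m/2$, almost all matrices therefore need $\tau=\Omega(n/\lg m)$. Our data structure escapes this count because its query algorithms are non-linear.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
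Apply Theorem~\ref{thm:keys} with $r=10^6$ and $q=2^{30}$, so that $\F$ contains $\F_2$. Then $D=2^{100s}$, $t\le(3r)^s\le D^{1/4}$ and $|\cP|=D^{O(1)}$. We may assume that $\gamma\le1$. Take the largest $s$ for which $|\cP|\le n^{\gamma/2}$. This gives $D=n^{\Omega(\gamma)}$.

Pad $M$ with zeros and cut it into blocks $M_{I,J}\in\F^{\cP\times D}$, and cut $v$ into blocks $v_J$. We store the keys $\kappa_p(v_J)$ for all $p$ and $J$. For each $I$, we also store the vector
\[
e_I=\sum_J\err(M_{I,J},v_J)\in\cA
\]
in a fixed basis of $\cA$. The number of stored bits is $O(n|\cP|t/D+m/D)=O(m/n^{\gamma/2}+m/D)$. The coordinate of $Mv$ at the point $p$ of block $I$ equals
\[
\sum_JZ^{I,J}_p\bigl(\kappa_p(v_J)\bigr)-e_I(p).
\]
To evaluate it, we read the keys at $p$ and all of $e_I$. These are $O(n/D^{3/4}+\sqrt n)$ bits, at positions that depend only on the query. This proves the first claim.

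For the circuit, let $m=n$ and take the largest $s$ for which $|\cP|\le\sqrt n$. Use one middle gate for each bit stored above and one output gate for each query. A bit of a key depends on $D$ inputs, so these gates have $O(n|\cP|t)=O(n^{13/8})$ incoming wires. The bits of the vectors $e_I$ have $O(n^2/D)$ incoming wires. The output gates have $O(n^2/D^{3/4}+n^{3/2})$ incoming wires. The total is $n^{2-\Omega(1)}$.
\end{proof}

\section{Deferred Proof of Key Scheme Theorem}
\label{sec:defer}
It remains to prove Theorem~\ref{thm:keys}. The set of points is $\cP=\F^k\times\F^{16k}$. We write a point as $p=(x,y)$, and we regard vectors in $\F^{\cP}$ as functions of $p$.

\paragraph{Frames and Degrees.}
A \emph{frame} is a system of coordinates $(x,w)$ on $\cP$, where $w=y-Hx$ for some matrix $H\in\F^{16k\times k}$. In any frame, the monomials $x^\alpha w^\beta$ with all exponents in $\{0,\dots,q-1\}$ form a basis of $\F^{\cP}$. We call them \emph{reduced}. The \emph{$x$-degree} of $x^\alpha w^\beta$ is $|\alpha|=\sum_i\alpha_i$. Let $V(d)$ be the span of the reduced monomials of $x$-degree at most $d$. Reducing exponents by the identity $\xi^q=\xi$ never raises the $x$-degree. Hence every polynomial in $(x,w)$ of $x$-degree at most $d$ defines a function in $V(d)$, and
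\begin{equation}
\label{eq:product}
V(d)\cdot V(d')\subseteq V(d+d').
\end{equation}

Let $\Delta=k(q-1)$. A reduced monomial is \emph{typical} if $0.49\Delta\le|\alpha|\le0.51\Delta$. The \emph{atypical space} of the frame is the span of the reduced monomials that are not typical. For a uniformly random reduced monomial, $|\alpha|$ is a sum of $k$ independent variables in $[0,q-1]$, and its mean is $\Delta/2$. By Hoeffding's inequality, the atypical space has dimension at most
\begin{equation}
\label{eq:atypical}
2\exp(-k/5000)\,|\cP|\le2|\cP|/D^2.
\end{equation}

The $t$ entries of a key are indexed by the sets $B\subseteq[k]$ of size $s$. For each such set, let
\[
\mu_B=\prod_{i\in B}x_i^{14r},
\]
which is a monomial of degree $14k$. Our first lemma supplies a frame for each column, together with polynomials that have high degree only in their own frame.

\begin{lemma}
\label{lem:pack}
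There are $D$ frames, with associated spaces $V_1(\cdot),\dots,V_D(\cdot)$, and functions $f_{j,B}\in\F^{\cP}$, such that for all $B$ and all $j,j'\in[D]$,
\[
f_{j,B}-\mu_B\in V_j(14k-1),\qquad\text{and}\qquad f_{j',B}\in V_j(12k)\ \text{ if } j'\ne j.
\]
\end{lemma}

Our second lemma concerns a single frame. It multiplies an arbitrary function by a bit that is hidden under errors of low degree.

\begin{lemma}
\label{lem:decode}
Fix a frame and functions $f_B$ with $f_B-\mu_B\in V(14k-1)$ for all $B$. For every $\varphi\in\F^{\cP}$, there is a function $\Phi:\cP\times\F^t\to\F$ with the following property. For every $\sigma\in\{0,1\}$ and all functions $z_B\in V(12k)$, the function
\[
p\ \longmapsto\ \Phi\Bigl(p,\bigl(\sigma f_B(p)+z_B(p)\bigr)_B\Bigr)-\sigma\varphi(p)
\]
lies in the atypical space.
\end{lemma}

The two lemmas give the key scheme as follows. Take the frames and functions of Lemma~\ref{lem:pack}, let $\cA_j$ be the atypical space of frame $j$, and define
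\[
\kappa_p(v)=\Bigl(\sum_{j=1}^Dv_jf_{j,B}(p)\Bigr)_B,\qquad\cA=\cA_1+\dots+\cA_D.
\]
By~\eqref{eq:atypical}, we have $\dim\cA\le2|\cP|/D$. Let $S$ have columns $\varphi_1,\dots,\varphi_D$. Apply Lemma~\ref{lem:decode} to frame $j$, the functions $f_{j,B}$ and the column $\varphi_j$, and call the result $\Phi_j$. The tables are
\[
Z_p(b)=\sum_{j=1}^D\Phi_j(p,b).
\]
Fix $v\in\{0,1\}^D$ and $j\in[D]$. As a function of $p$, entry $B$ of the key equals $v_jf_{j,B}+z_B$, where $z_B=\sum_{j'\ne j}v_{j'}f_{j',B}\in V_j(12k)$. Hence $p\mapsto\Phi_j(p,\kappa_p(v))-v_j\varphi_j(p)$ lies in $\cA_j$. Summing over $j$ gives~\eqref{eq:scheme}. We now prove the two lemmas, and then the bound on the running time.

\subsection{One Frame per Column}
\begin{proof}[Proof of Lemma~\ref{lem:pack}]
We use three standard ingredients.

The first is a list of linear forms $\ell_1,\dots,\ell_{16k}$ on $\F^k$, any $2k$ of which span the space of all linear forms. Equivalently, no nonzero $x$ is a common zero of $2k$ of them. If $q\ge16k$, take $\ell_a(x)=\sum_ix_i\lambda_a^{i-1}$ for distinct $\lambda_a\in\F$. In general, independent uniformly random forms fail with probability at most $q^k\cdot2^{16k}\cdot q^{-2k}$. This is less than $1$, since $q>70000>2^{16}$.

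The second is a list of words $c^1,\dots,c^D\in\{0,1\}^{16k}$, any two of which differ in at least $4k$ positions. By Hoeffding's inequality, a Hamming ball of radius $4k$ contains at most an $\exp(-2k)$ fraction of all words. A greedy choice thus finds at least $\exp(2k)\ge D$ such words.

The third is, for each $B$, a \emph{multilinear} homogeneous polynomial $\Lambda_B$ of degree $14k$ in $16k$ variables that satisfies the polynomial identity
\begin{equation}
\label{eq:lambda}
\Lambda_B\bigl(\ell_1(x),\dots,\ell_{16k}(x)\bigr)=\mu_B(x).
\end{equation}
To obtain it, we show by induction on $d\le14k$ that every monomial of degree $d$ in $x$ is a linear combination of products of $d$ forms $\ell_a$ with distinct indices. This is clear for $d=0$. A product of $d-1$ such forms leaves more than $2k$ indices unused, and any variable $x_i$ is a linear combination of the unused forms. So $x_i$ times the product is a linear combination of products of $d$ forms with distinct indices.

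Now let frame $j$ have coordinates $w_a=y_a-c^j_a\,\ell_a(x)$, and define
\[
Y_{j,a}=\begin{cases}y_a&\text{if }c^j_a=1,\\ \ell_a(x)-y_a&\text{if }c^j_a=0,\end{cases}
\qquad\qquad
f_{j,B}=\Lambda_B(Y_{j,1},\dots,Y_{j,16k}).
\]
Substituting $y_a=w_a+c^j_a\,\ell_a(x)$ shows that in frame $j$, for every $j'\in[D]$,
\[
Y_{j',a}=\begin{cases}\ell_a(x)\pm w_a&\text{if }c^{j'}_a=c^j_a,\\ \pm w_a&\text{if }c^{j'}_a\ne c^j_a.\end{cases}
\]
If $j'=j$, the first case applies to every $a$. When we expand $f_{j,B}$, the terms that contain no $w_a$ add up to $\mu_B$ by~\eqref{eq:lambda}. All other terms have $x$-degree at most $14k-1$, since $\Lambda_B$ has degree $14k$. If $j'\ne j$, at most $12k$ of the forms $Y_{j',a}$ involve $x$. Since $\Lambda_B$ is multilinear, $f_{j',B}$ has $x$-degree at most $12k$.
\end{proof}

\subsection{Decoding by Majority}
\begin{proof}[Proof of Lemma~\ref{lem:decode}]
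Call $\varphi$ \emph{decodable} if a function $\Phi$ as in the lemma exists for it. The decodable functions form a subspace, because the condition is linear in the pair $(\varphi,\Phi)$. This subspace contains the atypical space, for which $\Phi=0$ works. We show by induction on $|\alpha|$ that it also contains every typical monomial $x^\alpha w^\beta$. We may thus assume that all of $V(|\alpha|-1)$ is decodable.

As long as at least $s$ of the variables $x_i$ have exponent at least $14r$, we can divide the monomial by some $\mu_B$. Repeating this gives a factorization
\[
x^\alpha w^\beta=u\cdot\mu_{B_1}\cdots\mu_{B_P},
\]
where the sets $B_i$ need not be distinct, and $u$ is a reduced monomial in which fewer than $s$ of the $x_i$ have exponent at least $14r$. Since $q-1\ge700r$ and $r\ge100$, the $x$-degree $\rho$ of $u$ satisfies
\[
\rho\le14rk+s(q-1)=\Bigl(\frac{14r}{q-1}+\frac1r\Bigr)\Delta\le0.03\Delta.
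\]
We have $14kP=|\alpha|-\rho\ge0.46\Delta$, and therefore
\begin{equation}
\label{eq:many}
kP\ge0.03\Delta.
\end{equation}
Write $f_i=f_{B_i}$ and let $G=u\,f_1\cdots f_P$. By~\eqref{eq:product}, the function $G$ differs from $x^\alpha w^\beta$ by an element of $V(|\alpha|-1)$. So it suffices to show that $G$ is decodable.

For $b\in\F^t$, write $b_i=b_{B_i}$. For $J\subseteq[P]$, define
\[
\Pi_J(p,b)=u(p)\prod_{i\in J}b_i\prod_{i\notin J}\bigl(f_i(p)-b_i\bigr),
\qquad\text{and let}\qquad
\Phi_G=\sum_{J:\,|J|>P/2}\Pi_J.
\]
Summing over all $J\subseteq[P]$ gives $\sum_J\Pi_J(p,b)=G(p)$, whatever $b$ is. Now substitute $b_i=\sigma f_i+z_i$, where $z_i=z_{B_i}\in V(12k)$. Every factor $b_i$ and every factor $f_i-b_i$ becomes a function in $V(14k)$. There are two cases.
\begin{itemize}
\item If $\sigma=0$, then $b_i=z_i$, and $\Phi_G-\sigma G$ is the sum of the $\Pi_J$ with $|J|>P/2$.
\item If $\sigma=1$, then $f_i-b_i=-z_i$, and $\Phi_G-\sigma G$ is minus the sum of the $\Pi_J$ with $|J|\le P/2$.
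\end{itemize}
In both cases, at least $P/2$ of the $P$ factors in each term lie in $V(12k)$. By~\eqref{eq:product} and~\eqref{eq:many}, each term therefore has $x$-degree at most
\[
\rho+14kP-2k\cdot\frac P2=|\alpha|-kP\le0.51\Delta-0.03\Delta<0.49\Delta.
\]
Hence $\Phi_G-\sigma G$ lies in the atypical space, and $G$ is decodable.
\end{proof}

\subsection{Computing the Scheme}
Let $s=1$ and let $q$ be prime. Then $q>700k$, so we can use the explicit forms $\ell_a$. The greedy choice of the words $c^j$ takes $2^{O(k)}$ time. Each $\Lambda_B$ has at most $2^{16k}$ coefficients, and the induction above computes them in $2^{O(k)}$ field operations. We represent every function on $\cP$ by its list of values. This gives the functions $f_{j,B}$, and thus the maps $\kappa_p$, in $|\cP|^{O(1)}$ time. Gaussian elimination on the atypical monomials of all frames gives a basis of $\cA$.

In each frame, the atypical monomials together with the functions $G$, one for each typical monomial, span $\F^{\cP}$. Indeed, each $G$ equals its monomial up to terms of lower $x$-degree. Given $S$, we express $\varphi_j$ in this spanning set for frame $j$ by Gaussian elimination, and we let $\Phi_j$ be the corresponding linear combination of the functions $\Phi_G$. To evaluate $\Phi_G(p,b)$, expand the univariate polynomial
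\[
u(p)\prod_{i=1}^P\bigl(f_i(p)-b_i+b_iX\bigr)
\]
and add the coefficients of $X^d$ for $d>P/2$. Since $P\le q$, this takes $O(q^2)$ field operations. The tables have $|\cP|q^k\le|\cP|^2$ entries in all, so they are computed in $|\cP|^{O(1)}$ time. This completes the proof of Theorem~\ref{thm:keys}.

\end{document}
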